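\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}{Lemma}[section]
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{remarks}{Remarks}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\K}{\mathcal K}
\newcommand{\X}{\mathcal X}
\newcommand{\1}{\mathbf 1}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\flag}{flag}
\DeclareMathOperator{\as}{as}
\DeclareMathOperator{\inte}{int}

\title{Local limits, flags and variance asymptotics\\ for convex hulls in general convex bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

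\begin{abstract}
Calka, Schreiber and Yukich [\emph{Ann. Probab.} \textbf{41} (2013) 50--108] obtain variance asymptotics for random polytopes in the ball by re-scaling the sample near the boundary and showing that the re-scaled hull localizes. We carry out this program in an arbitrary convex body $K\subset\R^d$, $d\ge2$, for the volume and all face numbers. When $K$ is any polytope, simple or not, the normalized variances converge to universal positive multiples of the number of flags of $K$. With the normalization suited to the ball, they converge for every convex body to universal positive multiples of its affine surface area. When $K$ is subanalytic, each variance is asymptotic to a positive constant times a rational power of the sample size times an integer power of its logarithm. The results hold for Poisson and for binomial input.
\end{abstract}

\section{Introduction}\label{s1}

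Let $K\subset\R^d$, $d\ge2$, be a convex body of volume one. Denote by $K_\la$ the convex hull of a Poisson point process of intensity $\la$ in $K$, and by $K'_n$ the convex hull of $n$ independent uniform points of $K$. Ever since R\'enyi and Sulanke \cite{RS}, attention has centered on two kinds of statistics of these polytopes:
\begin{itemize}
\item the volume, denoted $\Vol$;
\item the number $f_k$ of $k$-dimensional faces, $k\in\{0,\ldots,d-1\}$.
\end{itemize}

Their means are known in considerable generality; see the survey \cite{ReS}. If $K$ is a polytope, let $\flag(K)$ be the number of its \emph{flags}, that is, of chains $G_0\subset\cdots\subset G_{d-1}$ of faces with $\dim G_i=i$. By B\'ar\'any and Buchta \cite{BB} and Reitzner \cite{ReC}, $\E f_k(K'_n)$ and $n\E\Vol(K\setminus K'_n)$ are asymptotic to universal multiples of $\flag(K)(\log n)^{d-1}$. For an arbitrary convex body, Sch\"utt \cite{S94} shows that $n^{2/(d+1)}\E\Vol(K\setminus K'_n)$ tends to a universal multiple of the \emph{affine surface area}
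\[
\as(K):=\int_{\partial K}\kappa(y)^{1/(d+1)}\,d\mathcal H^{d-1}(y),
\]
where $\kappa$ is the generalized Gauss curvature, which exists almost everywhere.

The corresponding question for variances was singled out by Weil and Wieacker (page 1431 of \cite{WW}). Orders of magnitude were found by Reitzner \cite{ReE,ReL} for smooth bodies, by B\'ar\'any and Reitzner \cite{BR1} for polytopes and by Pardon \cite{Pa} for all planar bodies. Exact asymptotics in polygons and in the disk go back to Groeneboom \cite{Gr}; see \cite{GRT} for a refinement. In higher dimensions they were obtained for the ball by Schreiber and Yukich \cite{SY} and by Calka, Schreiber and Yukich \cite{CSY}. Calka and Yukich then treated bodies with a $C^3$ boundary of positive curvature \cite{CY14} and \emph{simple} polytopes \cite{CY17}. These proofs use scaling transforms tailored to the boundary. They do not cover an octahedron, an intersection of two balls or a circular cylinder, and to our knowledge the variance asymptotics in such bodies have remained open.

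The aim of this paper is to remove the hypotheses of simplicity and smoothness. We prove the following results, each of which also holds with $K'_n$ and $n$ in place of $K_\la$ and $\la$. The constants $\sigma^2_F$ and $\tau^2_F$ are positive and finite, and depend only on $d$ and on the functional $F$.

\medskip
$\bullet$ For \emph{every polytope} $K$ (Theorem \ref{tpoly}),
\begin{equation}\label{i1}
\lim_{\la\to\infty}\frac{\Var f_k(K_\la)}{(\log\la)^{d-1}}=\sigma^2_{f_k}\flag(K),\qquad
\lim_{\la\to\infty}\frac{\la^2\Var\Vol(K_\la)}{(\log\la)^{d-1}}=\sigma^2_{\Vol}\flag(K).
\end{equation}
This is the second order counterpart of the B\'ar\'any--Buchta theorem. It extends Theorems 1.3 and 1.4 of \cite{CY17} from simple polytopes to all polytopes, where only the two-sided bounds of \cite{BR1} were available.

\medskip
$\bullet$ For \emph{every convex body} $K$ (Theorem \ref{tas}),
\begin{equation}\label{i2}
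\lim_{\la\to\infty}\la^{-\frac{d-1}{d+1}}\Var f_k(K_\la)=\tau^2_{f_k}\as(K),\qquad
\lim_{\la\to\infty}\la^{\frac{d+3}{d+1}}\Var\Vol(K_\la)=\tau^2_{\Vol}\as(K).
\end{equation}
This is the second order counterpart of Sch\"utt's theorem. It frees \cite{CY14} from all assumptions on $\partial K$.

\medskip
$\bullet$ For \emph{every subanalytic convex body} $K$, in particular for every convex body defined by finitely many polynomial inequalities, there are a rational number $a$, an integer $b\ge0$ and positive constants $c_F(K)$ such that (Theorem \ref{tsub})
\begin{equation}\label{i3}
\Var f_k(K_\la)\sim c_{f_k}(K)\la^a(\log\la)^b,\qquad
\Var\Vol(K_\la)\sim c_{\Vol}(K)\la^{a-2}(\log\la)^b .
\end{equation}
This covers circular cones and cylinders, for which the limits (\ref{i2}) vanish, as well as all bounded spectrahedra.

\medskip
The guiding idea comes from \cite{CSY}: once the sample is re-scaled to unit intensity near a boundary point, the hull is determined locally, so that the variance can be read off from an infinite volume model. We do not fix the transform or the limit model beforehand. Instead we write the variance as the integral, over $x\in K$, of a single continuous function of the blow-up $\la^{1/d}(K-x)$, taken modulo volume preserving linear maps. Paraboloids and orthants are two of the possible limits of these blow-ups.

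The main difficulty is that in a general body there is no moment bound uniform in $x$. For instance, one point close to the apex of a circular cone in $\R^d$, $d\ge3$, can destroy a number of faces growing like a power of $\la$. We control such points by a weighted $L^2$ inequality for the incidence relation between points and caps (Proposition \ref{pT}).

Several other ideas are borrowed. Expressing limiting variances through add-one costs goes back to Penrose and Yukich \cite{PY}, and bounding these costs by visible facets to Reitzner \cite{ReE}. Compactness of affinely normalized convex sets is due to Benz\'ecri \cite{Be} and was used for random polygons in \cite{Pa}. Our changes of variables are those used for floating bodies and means in \cite{SW,S91,S94,BSW}. We give no rates of convergence, and the constants are identified as integrals but not evaluated.

\section{Basic functionals and their re-scaled versions}\label{s2}

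We write $|A|$ for the Lebesgue measure of a set $A$, $A^\circ$ for its polar and $B$ for the closed unit ball. Unless otherwise indicated, $c$ and $C$ are positive constants which depend only on $d$ and may change at each occurrence.

\medskip
\emph{Functionals.} Let $\Xi:=\{f_0,\ldots,f_{d-1},\Vol\}$. For $F\in\Xi$ and finite $\X\subset\R^d$ put $F(\X):=F(\conv\X)$. The \emph{add-one cost} is $D_xF(\X):=F(\X\cup\{x\})-F(\X)$. The re-scaled functionals are
\[
F_\la:=F(\la^{1/d}K_\la),\qquad F'_n:=F(n^{1/d}K'_n).
\]
Thus $F_\la$ is either $f_k(K_\la)$ or $\la\Vol(K_\la)$.

\medskip
\emph{Admissible input.} A point process $\eta$ in a convex body $L$ is \emph{admissible} if either it is Poisson of intensity one, or $|L|=n$ is an integer at least $2d+2$ and $\eta$ consists of $n-1$ independent uniform points. For a convex body $A\subset L$, let $\eta(A)$ be the number of points in $A$. Let $E(A,s)$ be the event that some hyperplane spanned by $d$ points of $\eta\cap A$ bounds an open half-space $H$ with $|H\cap A|\ge s$ and $\eta\cap H\cap A=\emptyset$. For admissible input,
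\begin{equation}\label{basic}
\|\eta(A)\|_{8d}\le C(1+|A|),\quad P[\eta(A)\le d]\le Ce^{-|A|/4},\quad P[E(A,s)]\le2|A|^de^{-s/2}.
\end{equation}
The first two bounds are standard. The third is a union bound over $d$-tuples and the two sides of their hyperplane; in the binomial case it uses $(1-s/n)^{n-1-d}\le e^{-s/2}$.

\medskip
\emph{Wet parts.} A \emph{cap} of $L$ is an intersection of $L$ with a closed half-space, of positive volume. For $x\in\inte L$ put
\[
v_L(x):=\min\{|\Gamma|:\Gamma\text{ is a cap containing }x\},\qquad u_L(x):=|L\cap(2x-L)|,
\]
and let $W_L(t):=|\{v_L\le t\}|$ be the volume of the wet part \cite{BL}. We drop the subscript when no confusion can arise. The natural scale for our error terms is
\[
N(\la):=\la W_K(1/\la)=W_{\la^{1/d}K}(1).
\]

\medskip
\emph{Blow-ups.} Let $\K$ be the family of closed convex sets $L\subset\R^d$, bounded or not, with $0\in\inte L$. We say that $L_j\to L$ if the gauges $\|z\|_{L_j}:=\inf\{t>0:z\in tL_j\}$ converge to $\|z\|_L$ for each $z$. Equivalently, $L_j^\circ\to L^\circ$ in the Hausdorff metric. Put $u(L):=|L\cap(-L)|\in(0,\infty]$, which is infinite if $L$ contains a line. Two members of $\K$ are \emph{equivalent} if a linear map of determinant $\pm1$ takes one to the other, and a function $\theta$ on $\K$ is \emph{invariant} if it is constant on equivalence classes. For such $\theta$ we set
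\begin{equation}\label{I}
I_\la(\theta):=\la\int_K\theta\bigl(\la^{1/d}(K-x)\bigr)\,dx .
\end{equation}

\medskip
\emph{How the pieces fit.} Section \ref{s3} is deterministic and proves the $L^2$ inequalities for caps. Section \ref{s4} uses them to bound and to localize the add-one costs. Section \ref{s5} shows that $\Var F_\la=I_\la(\rho_F)$ for a continuous invariant function $\rho_F$, and compares the two kinds of input. Section \ref{s6} identifies the limits of the blow-ups, and Section \ref{s7} proves (\ref{i1})--(\ref{i3}).

\section{Caps and the cap transform}\label{s3}

Fix a convex body $L$ with support function $h_L$. For $\xi\in\R^d$ and $x\in L$ define
\[
p_\xi(x):=h_L(\xi)-\langle x,\xi\rangle\ge0,\qquad \Gamma_\xi:=\{x\in L:p_\xi(x)\le1\}.
\]
The sets $\Gamma_\xi$ are exactly the caps of $L$, and
\[
Q_x:=\{\xi:x\in\Gamma_\xi\}=(L-x)^\circ .
\]
A homothety centered at a zero of $p_\xi$ shows that
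\begin{equation}\label{dil}
|\Gamma_{\xi/s}|\le s^d|\Gamma_\xi|,\qquad s\ge1.
\end{equation}
We use two classical facts. By John's theorem, $c\le|M||M^\circ|\le C$ for every origin-symmetric convex body $M$. Also, $A-A\subset(d+1)(A-z)$ whenever $A$ is a convex body with centroid $z$.

\begin{lemm}\label{lcap}
\textup{(i)} For $x\in\inte L$ we have $u(x)/2\le v(x)\le Cu(x)$ and $c\le v(x)|Q_x|\le C$.

\textup{(ii)} For each cap $\Gamma$, the set of $\zeta\in\R^d$ such that $\Gamma\subset\Gamma_\zeta$ and $|\Gamma_\zeta|\le4^d|\Gamma|$ has measure at least $c/|\Gamma|$.
\end{lemm}

\begin{proof}
(i) The comparison of $u$ and $v$ is known \cite{BL}, but one argument gives all the claims. Let $M:=(L-x)\cap(x-L)$. A half-space containing $x$ contains at least half of $x+M$, so $u(x)\le2v(x)$. If $\zeta$ is the centroid of $Q_x$, then
\[
Q_x\subset M^\circ=\conv(Q_x\cup-Q_x)\subset Q_x-Q_x\subset(d+1)(Q_x-\zeta).
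\]
Hence $c\le u(x)|Q_x|\le C$. Let $y\in\Gamma_\zeta$ and $\omega\in M^\circ$. We have $\langle y-x,\zeta\rangle\ge-1$ and $\langle y-x,\zeta+\omega/(d+1)\rangle\le1$, so $\langle y-x,\omega\rangle\le2(d+1)$. Thus $x\in\Gamma_\zeta\subset x+2(d+1)M$, which gives $v(x)\le Cu(x)$.

(ii) Write $\Gamma=\Gamma_\xi$ and choose $y\in L$ with $p_\xi(y)=0$. Consider $\zeta=\xi/2+\omega$ with $\omega\in\frac14(\Gamma-\Gamma)^\circ$. These $\zeta$ form a set of measure at least $c/|\Gamma|$. If $x\in L$ and $m:=\max(1,p_\xi(x))$, then $y+(x-y)/m\in\Gamma$, and therefore
\[
\bigl|\langle y-x,\zeta\rangle-p_\xi(x)/2\bigr|\le m/4 .
\]
In particular $\langle y-x,\zeta\rangle\ge-1/4$ for all $x\in L$, that is, $p_\zeta(y)\le1/4$. Now use $p_\zeta(x)=p_\zeta(y)+\langle y-x,\zeta\rangle$. If $p_\xi(x)\le1$ we get $p_\zeta(x)\le1$, and if $p_\xi(x)>4$ we get $p_\zeta(x)>1$. So $\Gamma\subset\Gamma_\zeta\subset\Gamma_{\xi/4}$, and (\ref{dil}) concludes the proof.
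\end{proof}

For $f:\R^d\to[0,\infty)$ and $x\in\inte L$, define the \emph{cap transform} and its weighted version by
\[
Tf(x):=\int_{Q_x}f(\xi)\,d\xi,\qquad
T_{\log}f(x):=\int_{Q_x}\log\biggl(\frac{|\Gamma_\xi|}{v(x)}\biggr)f(\xi)\,d\xi .
\]
The logarithm is nonnegative on $Q_x$.

\begin{prop}\label{pT}
The operators $T$ and $T_{\log}$ map $L^2(\R^d)$ to $L^2(L)$, with norms bounded by a constant depending only on $d$.
\end{prop}

\begin{remark}
The kernel of $TT^*$ is comparable to $1/u((x+y)/2)$. The bound for $T$ is therefore a form of the boundedness of the Hilbert matrix of a convex domain, studied by Bampouras and Perfekt \cite{BP} and established in general by Bampouras \cite{Ba}. We include a direct proof. It is the extra logarithm in $T_{\log}$ that will allow us to pass to the limit in the variance.
\end{remark}

\begin{proof}
Take a nonnegative function in $C_c^\infty(\R)$ equal to one on $[0,1]$, and subtract from it a function in $C_c^\infty((-2,-1))$ with the same moments of orders $0,\ldots,d$. The difference $\chi$ satisfies $\chi\ge\1_{[0,1]}$ on $[0,\infty)$. Moreover $\chi(p)=\int\hat\chi(t)e^{itp}\,dt$, where $\hat\chi$ is a Schwartz function with $\hat\chi(t)=O(|t|^{d+1})$ at zero. Let $f$ on $\R^d$ and $\varphi$ on $L$ be nonnegative, bounded and of bounded support. Since $p_\xi(x)\ge0$, Plancherel's theorem yields
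\begin{align*}
\int_L\varphi\,Tf\,dx&\le\int_{\R^d}\int_L\chi(p_\xi(x))\varphi(x)f(\xi)\,dx\,d\xi\\
&=\int_\R\hat\chi(t)\int_{\R^d}f(\xi)e^{ith_L(\xi)}\int_L\varphi(x)e^{-it\langle x,\xi\rangle}\,dx\,d\xi\,dt\\
&\le\|f\|_2\|\varphi\|_2\int_\R|\hat\chi(t)|\,(2\pi/|t|)^{d/2}\,dt .
\end{align*}
The last integral is finite, which proves the claim for $T$.

The operator $TT^*$ has kernel $k(x,y):=|Q_x\cap Q_y|$. We claim that
\begin{equation}\label{gain}
\log\frac{|\Gamma_\xi|}{v(x)}\le C\int_{\Gamma_{\xi/2}}k(x,y)\,dy,\qquad \xi\in Q_x .
\end{equation}
Granting this, we have $T_{\log}f\le C\,TT^*T[f(2\,\cdot)]$ for $f\ge0$, and the proposition follows.

To prove (\ref{gain}), choose $\zeta\in Q_x$ with $|\Gamma_\zeta|=v(x)$, and for $0\le t\le1$ put
\[
A_t:=\{y\in L:\ p_\xi(y)\le2,\ tp_\zeta(y)\le2\}.
\]
Let $y\in A_t$ and $z:=(x+y)/2\in A_t$. Each $p_\omega$ is affine and nonnegative on $L$, which has two consequences. First, $\frac12Q_z\subset Q_x\cap Q_y$. Second, every $w\in L\cap(2z-L)$ satisfies $p_\xi(w)\le4$ and $tp_\zeta(w)\le4$, so that $x+(w-x)/4\in A_t$. Hence $u(z)\le4^d|A_t|$, and Lemma \ref{lcap}(i) gives
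\[
k(x,y)\ge c/|A_t|,\qquad y\in A_t .
\]
The sets $A_t$ decrease, and their volume varies continuously from $|A_0|=|\Gamma_{\xi/2}|\ge|\Gamma_\xi|$ to $|A_1|\le2^dv(x)$. Integrating over $A_1$, and over the successive differences on which the volume halves, we obtain
\[
\int_{A_0}k(x,y)\,dy\ge c\biggl(1+\log\frac{|A_0|}{|A_1|}\biggr).
\]
This implies (\ref{gain}).
\end{proof}

The next lemma takes the place of the economic cap covering theorem of \cite{BL}.

\begin{lemm}\label{lwet}
For $t>0$ and $s\ge1$,
\[
|\{\xi:|\Gamma_\xi|\ge t\}|\le Ct^{-2}W(t)\qquad\text{and}\qquad W(st)\le Cs^2W(t).
\]
\end{lemm}

\begin{proof}
The set $Z:=\{\xi:|\Gamma_\xi|\ge t\}$ is bounded. For $\xi\in Z$, the cap $\Gamma_\xi$ contains a cap of volume $t$, which lies in $\{v\le t\}$ up to a null set. By Proposition \ref{pT},
\[
t|Z|\le\int_{\{v\le t\}}T\1_Z\,dx\le CW(t)^{1/2}|Z|^{1/2},
\]
which is the first bound. If $t<v(x)\le st$, then $Q_x\subset Z$, and so $T\1_Z(x)=|Q_x|\ge c/(st)$. Therefore $W(st)-W(t)\le Cs^2t^2\|T\1_Z\|_2^2\le Cs^2t^2|Z|\le Cs^2W(t)$.
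\end{proof}

\section{Localization of add-one costs}\label{s4}

Throughout this section $F\in\Xi$, and $\eta$ is admissible in a convex body $L$. For fixed $x$, the set $\eta\cup\{x\}$ is a.s.\ in general position. Suppose that $\eta(L)>d$. Each facet $G$ of $\conv\eta$ then determines the cap $\Gamma(G)$ of $L$ lying on its outer side, and $G$ is \emph{visible} from $x$ if $x\in\Gamma(G)$. For $s\ge0$ put
\[
S_s(x):=\sum_{G\text{ visible from }x}(1+|\Gamma(G)|)\,\1(|\Gamma(G)|\ge s).
\]
When $\eta(L)\le d$ we set $S_s(x):=0$.

\begin{lemm}\label{lvis}
On the event $\{\eta(L)>d\}$, the cost $D_xF(\eta)$ is a.s.\ a function of $x$ and of the family of facets visible from $x$, and $|D_xF(\eta)|\le CS_0(x)$.
\end{lemm}

\begin{proof}
If no facet is visible, the cost is zero. Otherwise the added volume is the sum of the volumes of the pyramids $\conv(G\cup\{x\})\subset\Gamma(G)$ over visible $G$. The faces destroyed are those all of whose incident facets are visible. The faces created are $\{x\}$ and the pyramids with apex $x$ over faces lying in both a visible and an invisible facet. The facets containing a given face are connected through $(d-2)$-faces containing it. Hence a face of a visible facet lies in an invisible one exactly when it lies in a $(d-2)$-face which belongs to just one visible facet. So the visible facets determine the faces destroyed and created, and there are at most $2^d$ of each kind per visible facet.
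\end{proof}

\begin{lemm}\label{lmom}
There is $c_0=c_0(d)>0$ such that, with $g(\xi):=|\Gamma_\xi|^{5/4}e^{-c_0|\Gamma_\xi|}$, we have for $x\in\inte L$ and $s\ge0$
\begin{align}
\|S_s(x)\|_4&\le Cv(x)^{-1}e^{-c\max(s,v(x))},\label{m1}\\
\|D_xF(\eta)\|_4&\le C\bigl(Tg(x)+e^{-c|L|}\bigr),\label{m2}\\
\|D_xF(\eta)\|_4&\le Cv(x)^{-1}e^{-cv(x)}.\label{m3}
\end{align}
\end{lemm}

\begin{proof}
Let $Y_\zeta$ be the number of facets $G$ with $\Gamma(G)\subset\Gamma_\zeta$ and $|\Gamma_\zeta|\le4^d|\Gamma(G)|$. Applying Lemma \ref{lcap}(ii) to each visible facet gives
\[
S_s(x)\le C\int_{Q_x}|\Gamma_\zeta|(1+|\Gamma_\zeta|)\,Y_\zeta\,\1(|\Gamma_\zeta|\ge s)\,d\zeta .
\]
We have $Y_\zeta\le\eta(\Gamma_\zeta)^d$, and $Y_\zeta$ vanishes outside $E(\Gamma_\zeta,4^{-d}|\Gamma_\zeta|)$. By (\ref{basic}) and the Cauchy--Schwarz inequality,
\[
\|Y_\zeta\|_4\le C(1+|\Gamma_\zeta|)^d|\Gamma_\zeta|^{d/8}e^{-c|\Gamma_\zeta|}.
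\]
Since $d/8\ge1/4$, Minkowski's inequality shows, for $c_0$ small enough, that
\[
\|S_s(x)\|_4\le C\int_{Q_x}g(\zeta)\1(|\Gamma_\zeta|\ge s)\,d\zeta .
\]
On $Q_x$ we have $|\Gamma_\zeta|\ge v(x)$, and $|Q_x|\le C/v(x)$. This proves (\ref{m1}), as well as $\|S_0(x)\|_4\le CTg(x)$. On $\{\eta(L)\le d\}$ we have $|D_xF|\le C(1+|L|)$, so this event contributes at most $Ce^{-c|L|}$ to $\|D_xF\|_4$. Now (\ref{m2}) follows from Lemma \ref{lvis}, and so does (\ref{m3}), because $v(x)\le|L|$.
\end{proof}

The bound (\ref{m3}) is far from square integrable near $\partial L$. The following statement shows that the points where $v$ is small are nevertheless negligible, uniformly in $L$.

\begin{prop}\label{ptail}
If $|L|\ge1$, then $\int_L\E(D_xF)^2\,dx\le CW(1)$, and for $0<\eps\le1/2$,
\begin{equation}\label{tail}
\int_{\{v\notin[\eps,1/\eps]\}}\E(D_xF(\eta))^2\,dx\le C\biggl(\frac1{\log^2(1/\eps)}+e^{-c|L|}\biggr)W(1).
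\end{equation}
\end{prop}

\begin{proof}
Let $g_t(\xi):=g(\xi)\1(|\Gamma_\xi|\le t)$. For $t\le1$, Lemma \ref{lwet} gives
\[
\|g_t\|_2^2\le C\sum_{j\ge0}(2^{-j}t)^{5/2}(2^{-j-1}t)^{-2}W(1)\le Ct^{1/2}W(1).
\]
As $g$ is bounded, the same lemma gives $\|g-g_1\|_2^2\le CW(1)$, whence $\|g\|_2^2\le CW(1)$. Note that $W(1)\ge1$, because $L$ has a cap of volume one. Thus the second term in (\ref{m2}) contributes at most $Ce^{-c|L|}W(1)$ to either integral, and the first assertion follows from the boundedness of $T$.

If $v(x)<\eps$ and $|\Gamma_\xi|>\sqrt\eps$, then $\log(|\Gamma_\xi|/v(x))\ge\frac12\log(1/\eps)$. On $\{v<\eps\}$ we therefore have
\[
Tg\le Tg_{\sqrt\eps}+\frac2{\log(1/\eps)}T_{\log}g .
\]
By Proposition \ref{pT}, the integral of $(Tg)^2$ over this set is at most $C(\eps^{1/4}+\log^{-2}(1/\eps))W(1)$. Finally, by (\ref{m3}) and Lemma \ref{lwet}, the set $\{v>1/\eps\}$ contributes at most
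\[
C\sum_{j\ge0}e^{-c2^j/\eps}\,W(2^{j+1}/\eps)\le C\eps W(1).\qedhere
\]
\end{proof}

Where $v$ is not small, the cost localizes. The next lemma is our counterpart of Lemma 6.1 in \cite{CSY}. We first note that $|D_0F(\eta\cap RB)|\le C((1+\eta(L\cap RB))^d+R^d)$, so that by (\ref{basic})
\begin{equation}\label{crude}
\|D_0F(\eta\cap RB)\|_4\le C(1+R)^{d^2}.
\end{equation}

\begin{lemm}\label{lloc}
If $rB\subset L$ and $R\ge r>0$, then
\[
\|D_0F(\eta)\|_4\le C_r,\qquad \|D_0F(\eta)-D_0F(\eta\cap RB)\|_2\le C_re^{-c_rR},
\]
with constants depending only on $d$ and $r$.
\end{lemm}

\begin{proof}
The first bound is (\ref{m3}), since $v(0)\ge|rB|/2$. For the second we may assume $L\not\subset RB$. Put $A:=L\cap RB$. Suppose that a closed half-space $H$ contains both $0$ and a point of $L$ of norm at least $R$. Then the convex set $H\cap A$ contains a half-ball of $rB$ and a point of norm $R$, so
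\begin{equation}\label{long}
|H\cap A|\ge s:=cr^{d-1}R .
\end{equation}
In particular $|A|\ge s$. By (\ref{basic}) and (\ref{m1}), the event
\[
E:=\{\eta(A)\le d\}\cup E(A,s)\cup\{S_s(0)\ge1\}
\]
has probability at most $C_re^{-c_rR}$.

Outside $E$, both $\conv\eta$ and $\conv(\eta\cap A)$ are $d$-dimensional. Let $G$ be a facet of either one which is visible from $0$, with outer closed half-space $H$. Then $|H\cap A|<s$, and so $H\cap L\subset RB$ by (\ref{long}). Hence $G$ is also a facet of the other polytope, with the same outer half-space. By Lemma \ref{lvis} the two costs agree outside $E$. We conclude by H\"older's inequality, the first bound and (\ref{crude}).
\end{proof}

\section{Local representation of the variance}\label{s5}

Let $\eta$ be a Poisson process of intensity one in a convex body $L$. For $t\in[0,1]$, form $\eta^t$ by keeping each point of $\eta$ independently with probability $t$ and adding an independent Poisson process of intensity $1-t$ in $L$. The covariance identity for Poisson functionals (Theorem 20.2 of \cite{LP}) states that
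\begin{equation}\label{cov}
\Var F(\eta)=\int_L\int_0^1\E[D_xF(\eta)D_xF(\eta^t)]\,dt\,dx,
\end{equation}
provided that $\E F(\eta)^2$ and $\int_L\E(D_xF)^2dx$ are finite, as they are here. For bounded $L\in\K$ we accordingly define the \emph{variance density}
\begin{equation}\label{rho}
\rho_F(L):=\int_0^1\E[D_0F(\eta)D_0F(\eta^t)]\,dt .
\end{equation}
It is nonnegative, since $\eta$ and $\eta^t$ are i.i.d.\ conditionally on the retained points.

\begin{theo}\label{tloc}
For each $F\in\Xi$, the function $\rho_F$ extends to a continuous invariant function from $\K$ to $[0,\infty)$, with
\begin{equation}\label{rb}
\rho_F(L)\le Cu(L)^{-2}e^{-cu(L)},
\end{equation}
the right-hand side being zero if $u(L)=\infty$. For every convex body $K$ of volume one and every $\la\ge1$, the following hold.

\textup{(i)} $\Var F_\la=I_\la(\rho_F)\le CN(\la)$.

\textup{(ii)} For $0<\eps\le1/2$, the points $x$ with $\la v_K(x)\notin[\eps,1/\eps]$ contribute at most
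\[
C\bigl(\log^{-2}(1/\eps)+e^{-c\la}\bigr)N(\la)
\]
to $I_\la(\rho_F)$.

\textup{(iii)} As $n\to\infty$, $\Var F'_n=\Var F_n+o(N(n))$.
\end{theo}

\begin{proof}
\emph{Continuity.} If $L$ is bounded, $rB\subset L$ and $R\ge r$, then Lemma \ref{lloc} gives
\begin{equation}\label{trunc}
|\rho_F(L)-\rho_F(L\cap RB)|\le C_re^{-c_rR}.
\end{equation}
Applying this to $L\cap R'B$ with $R'\ge R$, we see that $\rho_F(L):=\lim_{R\to\infty}\rho_F(L\cap RB)$ exists for every $L\in\K$, and that (\ref{trunc}) persists. Let $L_j\to L$. Then the $L_j$ and $L$ contain a common ball $rB$, and for fixed $R$ the symmetric difference of $L_j\cap RB$ and $L\cap RB$ has volume tending to zero. Realize the pairs $(\eta,\eta^t)$ in these two sets as restrictions of one pair in $RB$. They coincide with probability tending to one, uniformly in $t$, so (\ref{crude}) yields $\rho_F(L_j\cap RB)\to\rho_F(L\cap RB)$. Together with (\ref{trunc}), this proves continuity.

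Invariance is clear for bounded $L$ and extends by continuity. For bounded $L$, (\ref{rb}) follows from (\ref{m3}) and Lemma \ref{lcap}(i). It extends to all $L$ because $u(L\cap RB)\uparrow u(L)$.

\emph{Proof of \textup{(i)} and \textup{(ii)}.} Apply (\ref{cov}) and Proposition \ref{ptail} to $L=\la^{1/d}K$, using $\rho_F(L-x)\le\E(D_xF(\eta))^2$.

\emph{Proof of \textup{(iii)}.} Let $L=n^{1/d}K$ with $n\ge2d+2$. We use the familiar interpolation by resampling; compare \cite{Ch}. Given $n$ independent uniform points of $L$, form a second sample by keeping each point with probability $t$ and otherwise replacing it by an independent copy. Let $\phi(t)$ be the expected product of the values of $F$ on the two samples, so that $\Var F'_n=\phi(1)-\phi(0)$. Let $\eta$ and $\eta^t$ now consist of the first $n-1$ points of the two samples; both are admissible. With $X,X'$ uniform in $L$ and independent of all else, differentiating in one retention probability at a time gives
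\[
\phi'(t)=n\,\E\bigl[F(\eta\cup\{X\})\bigl(F(\eta^t\cup\{X\})-F(\eta^t\cup\{X'\})\bigr)\bigr].
\]
Conditionally on $(\eta,\eta^t)$, the expectation is the covariance of $D_XF(\eta)$ and $D_XF(\eta^t)$. Therefore, with $\rho'_n(x):=\int_0^1\E[D_xF(\eta)D_xF(\eta^t)]\,dt$,
\begin{equation}\label{bin}
\biggl|\Var F'_n-\int_L\rho'_n(x)\,dx\biggr|\le\frac1n\biggl(\int_L\|D_xF(\eta)\|_2\,dx\biggr)^2 .
\end{equation}
The last integral is at most $CN(n)$. On $\{v\le1\}$ this follows from the Cauchy--Schwarz inequality and Proposition \ref{ptail}, and on $\{v>1\}$ from (\ref{m3}) and Lemma \ref{lwet}. Since $N(n)/n=W_K(1/n)\to0$, the right-hand side of (\ref{bin}) is $o(N(n))$.

Fix $\eps$ and let $v_L(x)\ge\eps$. By Lemma \ref{lcap}(i) and John's theorem, after a volume preserving affine map we may assume that $x=0$ and $rB\subset L$, where $r=c\eps^{1/d}$. By Lemma \ref{lloc}, restricting the input to $A:=L\cap RB$ changes each of $\rho'_n(0)$ and $\rho_F(L)$ by at most $C_re^{-c_rR}$.

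Put $q:=|A|/n$. Each of the $n-1$ indices independently places in $A$ a point common to both samples with probability $tq$, a point of the first sample alone with probability $(1-t)q(1-q)$, a point of the second alone with the same probability, and two distinct points with probability $(1-t)q^2$. These points are uniform in $A$. By Poisson approximation, the law of $(\eta\cap A,\eta^t\cap A)$ is within $C_R/n$ of its Poisson counterpart in total variation, uniformly in $t$. With (\ref{crude}) we get
\[
|\rho'_n(x)-\rho_F(L-x)|\le C_re^{-c_rR}+C_Rn^{-1/2}.
\]
As $R$ is arbitrary, the left-hand side tends to zero uniformly on $\{\eps\le v_L\le1/\eps\}$, a set of volume at most $C\eps^{-2}N(n)$. On its complement we apply (\ref{tail}) to both kinds of input. Letting $n\to\infty$ and then $\eps\to0$ proves (iii).
\end{proof}

\section{Local scaling limits}\label{s6}

In this section constants may also depend on $K$ and $\theta$. A \emph{test function} is a continuous invariant function $\theta$ on $\K$ with $|\theta(L)|\le Ce^{-cu(L)}$. We evaluate $I_\la(\theta)$ asymptotically in terms of the orthants and paraboloids
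\[
O_s:=[-s^{1/d},\infty)^d,\qquad
\Pi_h:=\{(z,t)\in\R^{d-1}\times\R:\ t\ge|z|^2/2-h\},\qquad s,h>0 .
\]
Since $u\le2v$, we have
\begin{equation}\label{Nup}
N(\la)\le e^2\la\int_Ke^{-\la u_K(x)}\,dx .
\end{equation}

\begin{prop}\label{ppoly}
If $K$ is a polytope, then $N(\la)=O((\log\la)^{d-1})$, and for every test function $\theta$,
\[
\lim_{\la\to\infty}\frac{I_\la(\theta)}{(\log\la)^{d-1}}=\frac{\flag(K)}{d!\,(d-1)!}\int_0^\infty\theta(O_s)\,ds .
\]
\end{prop}

\begin{proof}
The barycentric subdivision tiles $K$ by one simplex for each flag. Fix a flag $G_0\subset\cdots\subset G_{d-1}$, put $G_d:=K$, and let $z_i$ be the centroid of $G_i$. The corresponding simplex consists of the points
\[
x=z_0+\sum_{i=1}^dy_i(z_i-z_{i-1}),\qquad 1=:y_0\ge y_1\ge\cdots\ge y_d\ge0 .
\]
We use $(y_1,\ldots,y_d)$ as affine coordinates on all of $\R^d$, write $dx=J\,dy$, and put $s:=\la Jy_1\cdots y_d$.

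Describe $K$ by affine inequalities $\ell\ge0$, one for each facet, and let $j=j(\ell)$ be the least index with $\ell(z_j)>0$. Since $\ell(z_i)=0$ exactly when the facet contains $G_i$, we have $\ell(z_i)>0$ for all $i\ge j$. Every $j\in\{1,\ldots,d\}$ occurs, because some facet contains $G_{j-1}$ but not $G_j$. With $y_{d+1}:=0$ we have
\begin{equation}\label{ell}
\ell(x)=\sum_{i\ge j}\ell(z_i)(y_i-y_{i+1})=\ell(z_j)y_j+\sum_{i>j}\bigl(\ell(z_i)-\ell(z_{i-1})\bigr)y_i .
\end{equation}
On the simplex, the first expression gives $\ell(x)\ge cy_j$. The second then shows that $K$ contains the box $\{y':|y'_i-y_i|\le c'y_i,\ 1\le i\le d\}$ for a small constant $c'$. Hence
\begin{equation}\label{us}
\la u_K(x)\ge cs .
\end{equation}

Define new coordinates $w$, centered at $x$, by $y'_i=y_i(1+s^{-1/d}w_i)$. The passage from the Euclidean coordinates to $w$ multiplies volumes by $\la$, so the image of $K$ is equivalent to $\la^{1/d}(K-x)$. Suppose that $s$ is fixed and that $y_i/y_{i-1}\to0$ for $1\le i\le d$. Divide (\ref{ell}), evaluated at $y'$, by $\ell(z_j)y_j$. The resulting affine function of $w$ converges to $1+s^{-1/d}w_j$ if $j\ge1$, and to $1$ if $j=0$. Thus the image of $K$ converges to $O_s$ in $\K$.

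Now replace $y$ by $(a_1,\ldots,a_{d-1},s)$, where $y_i=\la^{-a_i}$ for $i<d$. Then
\[
\la\,dx=(\log\la)^{d-1}\,da\,ds,\qquad y_d=(s/J)\la^{-a_d},\qquad a_d:=1-a_1-\cdots-a_{d-1}.
\]
For fixed $s$, the indicator of the domain of $a$ converges almost everywhere to that of $\{0<a_1<\cdots<a_d\}$, a subset of $\R^{d-1}$ of volume $1/(d!\,(d-1)!)$. On this set all ratios $y_i/y_{i-1}$ tend to zero, so the integrand tends to $\theta(O_s)$. For $\la\ge e$ the domain lies in $[0,1+|\log(s/J)|]^{d-1}$, and by (\ref{us}) the integrand is bounded by $Ce^{-cs}$. Dominated convergence and summation over flags give the limit. The same domination applied to (\ref{Nup}) bounds $N(\la)$.
\end{proof}

\begin{prop}\label{pas}
For every convex body $K$ we have $N(\la)=O(\la^{(d-1)/(d+1)})$, and for every test function $\theta$,
\[
\lim_{\la\to\infty}\la^{-(d-1)/(d+1)}I_\la(\theta)=\as(K)\int_0^\infty\theta(\Pi_h)\,dh .
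\]
\end{prop}

\begin{proof}
Translate $K$ so that $r_0B\subset K$ for some $r_0>0$. Write $x=(1-\delta)y$, with $y\in\partial K$ and $0<\delta<1$, and let $\nu$ be the outer unit normal at $y$, which is unique for almost every $y$. Put $\beta:=1/(d+1)$ and $h:=\la^{2\beta}\delta\langle y,\nu\rangle$. Then
\[
\la\,dx=\la^{(d-1)/(d+1)}(1-\delta)^{d-1}\,dh\,d\mathcal H^{d-1}(y).
\]

Take orthonormal coordinates $(z,t)$ centered at $y$, with $t$ along $-\nu$. By Alexandrov's theorem, for almost every $y$ the body is given near $y$ by $t\ge q(z)/2+o(|z|^2)$, where $q$ is a nonnegative quadratic form of determinant $\kappa(y)$. Apply the parabolic scaling $(z,t)\mapsto(\la^\beta z,\la^{2\beta}t)$ of \cite{CSY}, which has determinant $\la$. For fixed $h$ it sends $x$ to $(O(\la^{-\beta}),h)$. Consequently $\la^{1/d}(K-x)$ is equivalent to a set which converges in $\K$ to
\[
\{(z,t):t\ge q(z)/2-h\}.
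\]
If $\kappa(y)=0$, this set contains a line and $\theta$ vanishes on it. If $\kappa(y)>0$, it is equivalent to $\Pi_{h'}$ with $h'=\kappa(y)^{-\beta}h$. In both cases the integral in $h$ of the limit equals $\kappa(y)^{\beta}\int_0^\infty\theta(\Pi_h)\,dh$.

It remains to find a dominating function. Let $r=r(y)$ be the radius of the largest ball $B_y\subset K$ containing $y$. Sch\"utt and Werner \cite{SW} prove that
\begin{equation}\label{roll}
\int_{\partial K}r(y)^{-\alpha}\,d\mathcal H^{d-1}(y)<\infty,\qquad 0<\alpha<1 .
\end{equation}
If $z\perp\nu$, then $y+z$ is within distance $|z|^2/(2r)$ of $B_y$. Since $K\supset(1-\delta)B_y+\delta r_0B$, the body $K$ contains the $(d-1)$-dimensional disk orthogonal to $\nu$ with center $x$ and radius $(1-\delta)\sqrt{2r\delta r_0}$. It also contains $x+\delta r_0B$. Using the convex hull of these two sets when $\delta\le1/2$, and the ball alone otherwise, we get $u_K(x)\ge cr^{(d-1)/2}\delta^{(d+1)/2}$. The integrand is therefore bounded by
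\[
C\exp\bigl(-c\,r(y)^{(d-1)/2}h^{(d+1)/2}\bigr).
\]
The integral of this function in $h$ is $Cr(y)^{-(d-1)/(d+1)}$, which is integrable by (\ref{roll}). This proves the limit and, through (\ref{Nup}), the bound on $N(\la)$.
\end{proof}

\section{Variance asymptotics}\label{s7}

For $F\in\Xi$ define
\begin{equation}\label{const}
\sigma_F^2:=\frac1{d!\,(d-1)!}\int_0^\infty\rho_F(O_s)\,ds,\qquad
\tau_F^2:=\int_0^\infty\rho_F(\Pi_h)\,dh .
\end{equation}
We can now state the main results. As before, $K$ has volume one.

\begin{theo}\label{tpoly}
For all $F\in\Xi$ we have $0<\sigma_F^2<\infty$, and for every polytope $K$,
\[
\lim_{\la\to\infty}\frac{\Var F_\la}{(\log\la)^{d-1}}=\lim_{n\to\infty}\frac{\Var F'_n}{(\log n)^{d-1}}=\sigma_F^2\flag(K).
\]
\end{theo}

\begin{theo}\label{tas}
For all $F\in\Xi$ we have $0<\tau_F^2<\infty$, and for every convex body $K$,
\[
\lim_{\la\to\infty}\frac{\Var F_\la}{\la^{(d-1)/(d+1)}}=\lim_{n\to\infty}\frac{\Var F'_n}{n^{(d-1)/(d+1)}}=\tau_F^2\as(K).
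\]
\end{theo}

\begin{theo}\label{tsub}
Let $K$ be a subanalytic convex body. There are $a\in\mathbb Q$ and an integer $b\ge0$ such that $N(\la)$ is of exact order $\la^a(\log\la)^b$. For all $F\in\Xi$ there is $c_F(K)\in(0,\infty)$ with
\[
\lim_{\la\to\infty}\frac{\Var F_\la}{\la^a(\log\la)^b}=\lim_{n\to\infty}\frac{\Var F'_n}{n^a(\log n)^b}=c_F(K).
\]
\end{theo}

\begin{remarks}
(i) A simple polytope has $d!\,f_0(K)$ flags, so $d!\,\sigma_F^2$ is the limiting variance per vertex found in \cite{CY17}. Likewise, taking for $K$ a ball identifies $\tau_F^2$ with the constants of \cite{CSY}, up to normalization.

(ii) Dual polytopes have equally many flags. An octahedron and a cube of the same volume thus have the same variance asymptotics. By the central limit theorem of B\'ar\'any and Reitzner \cite{BR2}, in every polytope $(F_\la-\E F_\la)/(\log\la)^{(d-1)/2}$ converges in law to a centered normal variable of variance $\sigma_F^2\flag(K)$.

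(iii) The function $u$ is multiplicative under Cartesian products, which often makes $a$ and $b$ easy to find. For a disk, $|\{u\le t\}|$ has order $t^{2/3}$, and for an interval it has order $t$. It follows that $\Var f_k(K_\la)$ is asymptotic to a positive multiple of $\la^{1/3}$ for a circular cylinder in $\R^3$, and of $\la^{1/3}\log\la$ for a product of two disks in $\R^4$.

(iv) Apart from positivity of the limits, the proofs apply unchanged to linear combinations of members of $\Xi$. By polarization, the three theorems also give the asymptotics of the covariance matrix of the volume and the face numbers.
\end{remarks}

Positivity will come from the lower bound of B\'ar\'any and Reitzner \cite{BR1}: for every convex body $K$ of volume one and every $F\in\Xi$,
\begin{equation}\label{low}
\liminf_{n\to\infty}\frac{\Var F'_n}{N(n)}>0 .
\end{equation}

\begin{proof}[Proof of Theorems \ref{tpoly} and \ref{tas}]
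For $m\ge2$ let $\theta_m:=\min(\rho_F,m)$. By Theorem \ref{tloc} this is a test function. By (\ref{rb}) and Lemma \ref{lcap}(i), the inequality $\rho_F(\la^{1/d}(K-x))>m$ forces $\la v_K(x)<Cm^{-1/2}$. For large $m$, Theorem \ref{tloc}(i) and (ii) therefore give
\begin{equation}\label{sand}
0\le\Var F_\la-I_\la(\theta_m)\le C\bigl(\log^{-2}m+e^{-c\la}\bigr)N(\la).
\end{equation}
Let $K$ be a polytope. Divide (\ref{sand}) by $(\log\la)^{d-1}$ and let $\la\to\infty$, using Proposition \ref{ppoly}. Then let $m\to\infty$, using monotone convergence. This gives the Poisson limit in Theorem \ref{tpoly}. The limit is finite because $\Var F_\la\le CN(\la)$, and the binomial limit follows from Theorem \ref{tloc}(iii). The same argument with Proposition \ref{pas} gives the limits in Theorem \ref{tas} and the finiteness of $\tau_F^2$.

Finally, $N(n)$ has exact order $(\log n)^{d-1}$ for a polytope and $n^{(d-1)/(d+1)}$ for a ball \cite{BL}. Hence (\ref{low}) shows that $\sigma_F^2$ and $\tau_F^2$ are positive.
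\end{proof}

For the last proof we recall some facts on globally subanalytic sets and functions \cite{DM}. The class contains all compact subanalytic sets and all semialgebraic sets, and it is closed under first order definitions. A globally subanalytic function of one variable has a convergent Puiseux expansion at infinity. Suppose that $\varphi(\la,x)$ is globally subanalytic and integrable in $x\in\R^d$ for each $\la>1$. By Comte, Lion and Rolin \cite{CLR} (see also Theorem 1.3 of \cite{CM}), the integral $\Phi(\la):=\int\varphi(\la,x)\,dx$ is a finite sum of finite products of globally subanalytic functions and of logarithms of positive such functions. For large $\la$ it is thus a polynomial in $\log\la$ whose coefficients are convergent Puiseux series. In particular,
\begin{equation}\label{clr}
\Phi(\la)=0\text{ for all large }\la,\quad\text{or}\quad\Phi(\la)\sim\gamma\la^a(\log\la)^b
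\end{equation}
for some $\gamma\ne0$, $a\in\mathbb Q$ and integer $b\ge0$.

\begin{proof}[Proof of Theorem \ref{tsub}]
For $x\in\inte K$, let $A(x)$ be the positive definite matrix for which $A(x)B$ is the unique ellipsoid of maximal volume in $(K-x)\cap(x-K)$. Put
\[
\Delta(x):=\det A(x),\qquad L_x:=A(x)^{-1}(K-x).
\]
The function $\Delta$, and for each $z$ the function $x\mapsto\|z\|_{L_x}$, are first order definable from $K$ and hence globally subanalytic. By John's theorem and Lemma \ref{lcap}(i), $cv_K\le\Delta\le Cv_K$. So by Lemma \ref{lwet}, the function
\[
\tilde N(\la):=\la|\{x:\la\Delta(x)\le1\}|
\]
satisfies $cN\le\tilde N\le CN$. By (\ref{clr}), $\tilde N(\la)\sim\gamma\la^a(\log\la)^b$ with $\gamma>0$. This proves the first assertion.

The set $\la^{1/d}(K-x)$ is equivalent to $(\la\Delta(x))^{1/d}L_x$. Moreover $L_x$ belongs to $\K_1:=\{L\in\K:B\subset L\}$, which is compact by Blaschke's selection theorem applied to the polars. Fix a small $\eps>0$. The function $(s,L)\mapsto\rho_F(s^{1/d}L)$ is continuous on $[\eps,1/\eps]\times\K_1$, and the continuous functions $s$ and $\|z\|_L$, $z\in\R^d$, separate the points of this space. By the Stone--Weierstrass theorem there are $z_1,\ldots,z_m\in\R^d$ and a polynomial $q$ such that, on this space,
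\[
\bigl|\rho_F(s^{1/d}L)-q(s,\|z_1\|_L,\ldots,\|z_m\|_L)\bigr|\le\eps^3 .
\]
Put
\[
\Phi_\eps(\la):=\la\int_{\{\eps\le\la\Delta\le1/\eps\}}q\bigl(\la\Delta(x),\|z_1\|_{L_x},\ldots,\|z_m\|_{L_x}\bigr)\,dx .
\]
The domain of integration contains $\{C\eps\le\la v_K\le1/(C\eps)\}$, and by Lemma \ref{lwet} its volume is at most $C\eps^{-2}N(\la)/\la$. Theorem \ref{tloc}(i) and (ii) give
\[
\limsup_{\la\to\infty}\frac{|\Var F_\la-\Phi_\eps(\la)|}{\tilde N(\la)}\le C\bigl(\log^{-2}(1/\eps)+\eps\bigr).
\]
The ratio $\Phi_\eps/\tilde N$ is bounded, and (\ref{clr}) applies to its numerator and denominator, so it converges. As $\eps$ is arbitrary, the upper and lower limits of the bounded function $\Var F_\la/\tilde N(\la)$ coincide. By Theorem \ref{tloc}(iii), $\Var F'_n/\tilde N(n)$ has the same limit, which is positive by (\ref{low}).
\end{proof}

\end{document}
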